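\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pt}{\mathrm{pt}}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}
\title[Augmentations and systolic volume]{Augmentations and the systolic volume of regular contact forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We answer a question of \'Alvarez Paiva and Balacheff, who asked whether
regular contact forms with the same kernel have the same systolic volume.
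In every odd dimension at least nine, we find contact structures whose
regular forms realize arbitrarily many systolic volumes.
By transporting augmentations between two regular forms and filtering by
covering multiplicity, we show that the volumes can differ only if both
orbit spaces contain holomorphic spheres whose Chern number exceeds their
area, and each normalized form is somewhere at least twice the other.
In dimension five the volumes always agree. For simply connected
five-manifolds, the contact structure also determines the orbit space up
to a homeomorphism preserving the symplectic and canonical classes.
This settles a question of Lerman on contact structures on $S^2\times S^3$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

We investigate how much of a prequantization bundle is remembered by
its contact structure.

Let $(M^{2n+1},\xi)$ be a closed connected cooriented contact manifold.
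A supporting contact form $\beta$ is \emph{regular}, or \emph{Zoll},
if all its Reeb orbits are closed with the same minimal period.
We always rescale so that this period is $1$.
By Boothby and Wang \cite{BoW58}, the orbit map
$\pi:M\to B$ is a principal circle bundle, and $d\beta=\pi^*\omega$
for an integral symplectic form $\omega$.
We call $(B,\omega)$ the \emph{base} of $\beta$ and denote minus the
Euler class by $e\in H^2(B;\mathbb Z)$.
The \emph{systolic volume} of $\beta$ is the positive integer
\[
 \vol(\beta)=\int_M\beta\wedge(d\beta)^n=\int_B\omega^n.
\]

For Zoll metrics, this number was introduced by Weinstein \cite{Wei74}.
\'Alvarez Paiva and Balacheff \cite{APB14} identified regular forms as
the critical points of the systolic ratio, and Abbondandolo and Benedetti
\cite{AbB23} proved that they are its local maximizers.
The value of the local maximum at $\beta$ is $1/\vol(\beta)$.
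The following question from \cite[Section~3]{APB14} thus asks whether
all local maxima on a contact manifold have the same value.

\begin{question*}
Let $\beta$ and $\beta'$ be regular contact forms with contactomorphic
kernels. Is $\vol(\beta)=\vol(\beta')$?
\end{question*}

The same authors ask whether such forms can fail to be strictly
contactomorphic. In dimension three the volumes agree, because
$\vol(\beta)$ is the order of the torsion of $H_1(M;\mathbb Z)$;
see \cite{BeK21}.

Already in dimension five, the topology of $M$ gives no such formula.
For coprime integers $a\ge b\ge1$, let $\xi_{a,b}$ be the contact
structure whose base is $S^2\times S^2$ with factors of areas $a$ and
$b$. The total space is $S^2\times S^3$, and the systolic volume is
$2ab$. Lerman showed that $\xi_{a,b}$, as a complex vector bundle,
depends only on $a-b$. He asked whether structures with the same value
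of $a-b$ are contactomorphic \cite[Question~1]{Ler03}.

Contact homology has been applied to related equivalence problems
by Boyer and Pati \cite{BoP14} and by Hamilton \cite{Ham13}.
Hamilton extracts information on the divisibility of the canonical
class of the base, which equals $2$ for every $\xi_{a,b}$.
More recently, Zhou \cite{Zho26} used Rabinowitz Floer homology of
prequantization bundles to recognize the homotopy type of
$\mathbb{CP}^n$.

Related to our approach is the work of Xie \cite{Xie26} on closed Reeb
orbits. Xie filters the contact algebra of a connection form by the
covering multiplicity of the fiber, chooses an augmentation one
multiplicity at a time, and pulls it back to an arbitrary supporting
form by a cobordism map. The maps that control these choices are
triangular with invertible diagonal \cite[Section~4.1]{Xie26}.
In this paper, we borrow the filtration by covering multiplicity and
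compare two regular forms by relative Gromov--Witten invariants.
This shows that only one kind of holomorphic sphere can change
the volume. We then construct examples in which such spheres are
present and the volume does change.

\subsection{Main results}

Our first theorem gives a negative answer to the Question.

\begin{theorem}\label{thm:examples}
For all integers $n\ge4$ and $N\ge2$, there is a closed simply connected
contact manifold of dimension $2n+1$ with $N$ regular supporting forms
whose systolic volumes are pairwise distinct.
The bases of these forms are smooth projective varieties.
\end{theorem}

In particular, regular forms with the same kernel need not be strictly
contactomorphic after rescaling.

In the remaining statements, $\beta$ and $\beta'$ are regular forms
supporting $\xi$, with bases $(B,\omega)$ and $(B',\omega')$.
Contactomorphisms that reverse the coorientation are covered by
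replacing $\beta'$ with $-\beta'$.
No K\"ahler, monotonicity, or semipositivity assumption is made.

\begin{theorem}\label{thm:criterion}
Let $\rho=\max_M(\beta/\beta')$. Assume that, for some
$\omega$-compatible almost complex structure $J_B$, the class $A$ of
every $J_B$-holomorphic sphere in $B$ satisfies
\begin{equation}\label{eq:hypothesis}
 \omega(A)\le\rho-1
 \quad\Longrightarrow\quad
 c_1(TB)[A]\le\omega(A).
\end{equation}
Then the following hold.
\begin{enumerate}
\item We have $\vol(\beta)=\vol(\beta')$.
\item If $b_1(M)=0$, there is an isomorphism
$\theta:H^2(B;\mathbb Z)\to H^2(B';\mathbb Z)$ with
$\theta(e)=e'$, $\theta(c_1(TB))=c_1(TB')$, and
\[
 \int_By_1\cdots y_n=\int_{B'}\theta(y_1)\cdots\theta(y_n)
 \qquad(y_1,\ldots,y_n\in H^2(B;\mathbb Z)).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Condition \eqref{eq:hypothesis} is empty when $\rho<2$.
On any contact manifold, therefore, $\beta<2\beta'$ implies
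$\vol(\beta)=\vol(\beta')$.
The condition holds for every $\rho$ if $(B,L)$ is a polarized
manifold with $K_B+L$ nef.
The bases in Theorem~\ref{thm:examples} are covered by lines of area
$1$ and Chern number $n-1$.
\end{remark}

\begin{theorem}\label{thm:five}
If $\dim M=5$, then $\vol(\beta)=\vol(\beta')$.
If $M$ is also simply connected, there is an orientation-preserving
homeomorphism $B'\to B$ that pulls back $[\omega]$ to $[\omega']$
and $c_1(TB)$ to $c_1(TB')$.
\end{theorem}

\begin{corollary}\label{cor:lerman}
The contact structures $\xi_{a,b}$ on $S^2\times S^3$, with
$a\ge b\ge1$ coprime, are pairwise non-contactomorphic.
\end{corollary}

\begin{remark}
The prequantization of any primitively polarized K3 surface is a
contact structure on $\#_{21}(S^2\times S^3)$ with $c_1=0$.
The linearized contact homology computed in
\cite[Theorem~1.1]{Xie26} is independent of the polarization.
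By Theorem~\ref{thm:five}, polarizations of different degrees
nevertheless give different contact manifolds.
\end{remark}

\begin{remark}
We do not decide the Question in dimension seven.
By Theorem~\ref{thm:criterion}, both bases of a seven-dimensional
counterexample would have to contain spheres with Chern number larger
than their area.
\end{remark}

\subsection{Outline of the proofs}

We compactify the cobordism between $\beta$ and a multiple of $\beta'$
to a closed symplectic manifold $X$ containing $B$ and $B'$ as disjoint
divisors. Since we need to insert cohomology classes, we describe
cobordism maps and augmentations by relative Gromov--Witten invariants,
in the spirit of \cite[Section~2.9]{EGH00}.

In Section~\ref{sec:transport}, we study the image of the lowest
generator for $\beta'$ under the cobordism map.
The disk bundle over $B$ gives a family of augmentations that is
triangular in the covering multiplicity, and hence detects this image.
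Its values are absolute invariants of $X$.
Examining the largest multiplicity that occurs, we show that the image
is linear in the lowest generator for $\beta$.
Thus $X$ is swept out by spheres that meet each divisor once.
In Section~\ref{sec:invariance}, the associativity relation moves
products of divisor classes from $B'$ to $B$ along these spheres.
This proves Theorem~\ref{thm:criterion}. In dimension five, the bases
that violate \eqref{eq:hypothesis} can be listed and treated directly.

The examples of Section~\ref{sec:examples} are projective bundles over
Dolgachev surfaces. Their prequantizations bound subcritical Stein
domains, which we identify by the $h$-principle.
That section does not use holomorphic curves.

\section{Preliminaries}

\subsection{Compactified cobordisms}

Let $\alpha_-<\alpha_+$ be positive constant multiples of regular forms
supporting $\xi$. Their graphs bound a compact region in the
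symplectization. Collapsing the Reeb orbits in its boundary by
symplectic cuts \cite{Ler95} gives a closed symplectic manifold
$X(\alpha_+,\alpha_-)$. Topologically, it is the double mapping cylinder
of the two orbit maps.

In Sections~2--4.1 we assume the hypothesis of
Theorem~\ref{thm:criterion}. Fix $c>\rho$ such that $(\rho,c]$ contains
no integer, and set
\[
 X=X(c\beta',\beta).
\]
It contains disjoint symplectic divisors $D\cong B'$ and $Z\cong B$.
We use the same letters for their Poincar\'e duals, so that
\begin{equation}\label{eq:normal}
 D|_D=e',\qquad Z|_Z=-e,\qquad D\smile Z=0.
\end{equation}
Curve classes are taken modulo torsion. For such a class $C$, put
$d(C)=C\cdot D$, $m(C)=C\cdot Z$, and $c_1(C)=c_1(TX)[C]$.
By Stokes' theorem, the symplectic area of $C$ is
\begin{equation}\label{eq:area}
 c\,d(C)-m(C).
\end{equation}

Choose a compatible almost complex structure $J$ on $X$ that preserves
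$TD$ and $TZ$ and restricts to $J_B$ on $Z$.
A class is \emph{effective} if it is a sum, possibly empty,
of classes of $J$-holomorphic spheres.

\begin{lemma}\label{lem:classes}
The following assertions hold.
\begin{enumerate}
\item Every nonconstant $J$-holomorphic sphere has $d\ge0$.
If $d=0$, it lies in $Z$ and has $m<0$.
\item If $C$ is effective and $d(C)=1$, then $m(C)\le\rho$.
\item Let $d(C)=1$, $m(C)\ge1$, and $d(A)=0$.
If $A$ and $C-A$ are effective, then $c_1(A)\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:normal}, a nonconstant sphere in $D$ has $d>0$, and one
in $Z$ has $d=0$ and $m<0$. Any other has $m\ge0$ by positivity of
intersections, and hence $d>0$ by \eqref{eq:area}. This proves (i).
Assertion (ii) follows from \eqref{eq:area} and the choice of $c$.

In (iii), $A$ is a sum of classes of spheres in $Z$, and (ii) gives
\[
 \omega(A)=-m(A)=m(C-A)-m(C)\le\rho-1.
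\]
Thus \eqref{eq:hypothesis} applies to each of these spheres, and
$c_1(A)=c_1(TB)[A]-\omega(A)\le0$.
\end{proof}

\subsection{Gromov--Witten invariants}\label{subsec:gw}

We use the rational genus-zero Gromov--Witten invariants of closed
symplectic manifolds, with descendants, as in
\cite{LR01,HLR08,McD09}.
Unless stated otherwise, cohomology has rational coefficients,
classes are even and homogeneous, and $\deg$ denotes half the
cohomological degree. The point class $\pt$ of $X$ has degree $n+1$.

For a list of insertions $S=(\tau_{k_1}x_1,\ldots,\tau_{k_r}x_r)$,
where $\tau_0x=x$, write $\langle S\rangle_C$ for the invariant in
class $C$. Define $\{S\}_C\in H^*(X)$ by
$\int_X\{S\}_C\smile x=\langle S,x\rangle_C$.
The dimension formula reads
\begin{equation}\label{eq:degree}
 \deg\{S\}_C=2-c_1(C)+\sum_{i=1}^r(\deg x_i+k_i-1).
\end{equation}
In particular, $\langle\pt\rangle_C\ne0$ implies $c_1(C)=2$.

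We use the following standard properties.
The invariants vanish in non-effective classes.
The invariant $\langle S\rangle_0$ is a multiple of
$\int_Xx_1\cdots x_r$ and vanishes for $r<3$. Without descendants, it
equals this integral for $r=3$ and vanishes for $r>3$.
For $C\ne0$ and $y\in H^2(X)$, the divisor equation gives
$\langle y,S\rangle_C=(y\cdot C)\langle S\rangle_C$,
provided that $yx_i=0$ whenever $k_i>0$.
The associativity relation states that
\begin{equation}\label{eq:wdvv}
 \sum\bigl\langle x_1,x_2,S_1,\{x_3,x_4,S_2\}_A\bigr\rangle_{C-A}
\end{equation}
is symmetric in $x_1,\ldots,x_4$.
For $k\ge1$, the topological recursion relation is
\begin{equation}\label{eq:trr}
 \langle\tau_kx_1,x_2,x_3,S\rangle_C
 =\sum\bigl\langle x_2,x_3,S_1,
   \{\tau_{k-1}x_1,S_2\}_A\bigr\rangle_{C-A}.
\end{equation}
Both sums run over all classes $A$ and all splittings
$S=S_1\sqcup S_2$.

Let $i:Z\to X$ be the inclusion, and set $I=i_*H^*(Z)$.
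This ideal is the annihilator of $\ker i^*$ under the Poincar\'e
pairing. It contains $\pt$, it is annihilated by $D$, and its part of
degree one is $\mathbb QZ$.

\begin{lemma}\label{lem:support}
Let $d(A)=0$.
\begin{enumerate}
\item If $S$ contains a class from $I$, then $\{S\}_A\in I$.
\item If $S$ contains a class divisible by $D$, then
$\langle S\rangle_A=0$ for $A\ne0$.
The same holds for $A=0$ if another insertion lies in $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $A\ne0$, all stable maps in class $A$ lie in $Z$ by
Lemma~\ref{lem:classes}(i). An invariant with an insertion from
$\ker i^*$ therefore vanishes, which gives both assertions.
For $A=0$, use that $I$ is an ideal annihilated by $D$.
\end{proof}

\subsection{Relative invariants and degeneration}\label{subsec:relative}

We denote genus-zero invariants relative to $Z$ by
\[
 \langle S\mid(\ell_1,\delta_1),\ldots,(\ell_r,\delta_r)\rangle_C.
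\]
Here the contact orders $\ell_j\ge1$ sum to $C\cdot Z$, and
$\delta_j\in H^*(Z)$. These numbers are deformation invariant and
vanish in non-effective classes.

Suppose that a symplectic cut decomposes a closed manifold
$\widetilde X$ into $X\cup_ZY$, and that each insertion is supported
on one side of the cut. The degeneration formula
\cite{LR01,IP04}, stated with descendants in
\cite[Section~3]{HLR08}, computes the sum of the invariants of
$\widetilde X$ over all classes with a given image in $H_2(X\cup_ZY)$.
In genus zero it is a sum over bipartite trees, each weighted by the
inverse order of its automorphism group. A vertex contributes a
relative invariant of $(X,Z)$ or $(Y,Z)$. An edge of contact order
$\ell$ contributes $\ell$ times the diagonal class of $Z$.

We also need one computation. Let $Y\to B$ be the
$\mathbb{CP}^1$-bundle obtained by completing a line bundle, with fiber
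class $F$. Take invariants relative to one of its two distinguished
sections, and let $i$ be the inclusion of the other. Then
\begin{equation}\label{eq:fiber}
 \langle\tau_{j-1}(i_*\delta)\mid(\ell,\delta')\rangle_{\ell F}
 =\begin{cases}
   0,&j<\ell,\\[2pt]
   \dfrac1{\ell!}\displaystyle\int_B\delta\,\delta',&j=\ell;
  \end{cases}
\end{equation}
see \cite[Section~1.2]{MaP06} and \cite[Section~7]{HLR08}.
Moreover, $\langle\;\mid(1,\pt)\rangle_F=1$.

\section{Transport of augmentations}\label{sec:transport}

\subsection{The cobordism map and its linearizations}

Choose a homogeneous basis $(e_\nu)$ of $H^{\mathrm{even}}(B)$ with
$e_0=1$, and let $(e^\nu)$ be the dual basis. Consider the polynomial
algebra
\[
 \mathcal A=\mathbb Q[q_{\ell,\nu}:\ell\ge1].
\]
It plays the role of the even part of the contact algebra of $\beta$,
with $\ell$ as the covering multiplicity. We abbreviate $q=q_{1,0}$.

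For a class $C$ in $X$ with $d(C)=1$, define
\[
 \Phi_C=\sum_{r\ge0}\frac1{r!}\sum_{\ell_j,\nu_j}
 \ell_1\cdots\ell_r\,
 \langle\pt\mid(\ell_1,e_{\nu_1}),\ldots,(\ell_r,e_{\nu_r})\rangle_C\,
 q_{\ell_1,\nu_1}\cdots q_{\ell_r,\nu_r}\in\mathcal A.
\]
By the dimension formula for relative invariants, every monomial of
$\Phi_C$ satisfies
\begin{equation}\label{eq:monomial}
 \sum_j\ell_j=m(C),\qquad
 \sum_j(\ell_j-1+\deg e_{\nu_j})=c_1(C)-2.
\end{equation}
By \eqref{eq:area} and compactness, only finitely many $\Phi_C$ are
nonzero.

Let $\widetilde X$ decompose into $X\cup_ZY$, and let $\mathbf t$ be a
formal linear combination of insertions supported in $Y\setminus Z$.
Define an augmentation of $\mathcal A$, with values in a ring of formal
series, by
\[
 \varepsilon_Y(q_{\ell,\nu})
 =\sum_{C',k}\frac{z^{C'}}{k!}
  \langle\mathbf t^k\mid(\ell,e^\nu)\rangle^Y_{C'}.
\]
Here $\mathbf t^k$ stands for $k$ copies of $\mathbf t$, and the
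exponent of $z$ is taken in $H_2(X\cup_ZY)$ modulo torsion.

\begin{lemma}\label{lem:composition}
We have
\begin{equation}\label{eq:composition}
 \sum_{\widetilde C\cdot D=1}\ \sum_{k\ge0}
 \frac{z^{\widetilde C}}{k!}
 \langle\pt,\mathbf t^k\rangle^{\widetilde X}_{\widetilde C}
 =\sum_{d(C)=1}z^C\,\varepsilon_Y(\Phi_C).
\end{equation}
\end{lemma}

\begin{proof}
Apply the degeneration formula with the point constraint in $X$.
A vertex on the $X$-side carries a nonzero effective class with
$m\ge0$, so it has $d\ge1$ by Lemma~\ref{lem:classes}(i).
Hence there is exactly one such vertex, and every vertex on the
$Y$-side has exactly one edge. The other insertions at a $Y$-vertex are
even, so only even classes contribute along its edge.
The resulting sum is the right-hand side.
\end{proof}

We first take $\widetilde X=X$ and cut along the graph of
$(1+\eta)\beta$ for a small $\eta>0$.
The upper piece is deformation equivalent to $(X,Z)$, and the lower
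piece $Y$ is a $\mathbb{CP}^1$-bundle over $B$. Take
\[
 \mathbf t=\sum_{j\ge1}\sum_\nu t_{j,\nu}\,\tau_{j-1}(i_*e_\nu),
\]
where $i$ is the inclusion of the bottom divisor.
The projection of $Y$ to $B$ induces a map $X\cup_ZY\to X$, by which
we regard all exponents in \eqref{eq:composition} as classes in $X$.
We choose the almost complex structure on $Y$ so that this projection
is holomorphic for $J_B$. Then
\begin{equation}\label{eq:leading}
 \varepsilon_Y=\varepsilon^0
 +\bigl(\text{terms in $z^A$ with $A\ne0$ effective and $d(A)=0$}\bigr),
\end{equation}
where the algebra map
$\varepsilon^0:\mathcal A\to\mathbb Q[[t_{j,\nu}]]$ counts covers of
the fibers.

\begin{lemma}\label{lem:injective}
The map $\varepsilon^0$ is injective.
\end{lemma}

\begin{proof}
Consider a nonzero polynomial in the $q_{\ell,\nu}$ with $\ell\le L$,
and set $t_{j,\nu}=0$ for $j>L$. By \eqref{eq:fiber}, the linear part of
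$\varepsilon^0(q_{\ell,\nu})$ is $t_{\ell,\nu}/\ell!$ plus a combination
of the $t_{j,\mu}$ with $j>\ell$. These linear forms are independent.
Expand the polynomial at the point $\varepsilon^0(q_{\ell,\nu})|_{t=0}$.
Its lowest nonzero homogeneous part remains nonzero after these linear
forms are substituted, and gives the lowest term of its image.
\end{proof}

\begin{remark}
Lemma~\ref{lem:injective} resembles the triangularity argument of
\cite[Lemma~4.4]{Xie26}. The same triangularity underlies the
correspondence between absolute and relative invariants in
\cite{MaP06,HLR08}.
\end{remark}

\subsection{The largest covering multiplicity}

\begin{proposition}\label{prop:excess}
If $d(C)=1$ and $c_1(C)>2$, then $\Phi_C=0$.
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the set of effective classes with $d=1$, $m\ge1$,
and $c_1>2$. By Lemma~\ref{lem:classes}, $m$ is bounded on
$\mathcal E$. The same lemma shows that, if $C\in\mathcal E$,
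$d(A)=0$, and both $A\ne0$ and $C-A$ are effective, then
\begin{equation}\label{eq:closure}
 C-A\in\mathcal E,\qquad m(C-A)>m(C).
\end{equation}
Suppose that the proposition fails. By \eqref{eq:monomial}, we then have
$\Phi_C\ne0$ for some $C\in\mathcal E$.

\textit{Step 1.} We pass to absolute invariants.
Choose such a class $C$ with $m(C)$ maximal.
By \eqref{eq:leading} and \eqref{eq:closure}, the coefficient of $z^C$
on the right of \eqref{eq:composition} is $\varepsilon^0(\Phi_C)$.
It is nonzero by Lemma~\ref{lem:injective}. Thus
\begin{equation}\label{eq:absolute}
 \langle\pt,\tau_{k_1}x_1,\ldots,\tau_{k_r}x_r\rangle_C\ne0
 \qquad\text{for some $C\in\mathcal E$ and $x_1,\ldots,x_r\in I$}.
\end{equation}
Among all invariants of this form, choose one that first maximizes
$m(C)$ and then minimizes $k_1+\cdots+k_r$.
Since $c_1(C)\ne2$, we have $r\ge1$.
By the divisor equation, adding or removing an insertion $D$ does not
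change such an invariant.

\textit{Step 2.} We show that all $k_j$ vanish.
Suppose that $k_1\ge1$, and let $S$ consist of the insertions with
index at least two. By \eqref{eq:trr}, our invariant equals
\[
 \sum\bigl\langle D,\pt,S_1,
 \{\tau_{k_1-1}x_1,S_2\}_A\bigr\rangle_{C-A}.
\]
By Lemma~\ref{lem:support}(ii), a nonzero term has $d(C-A)=1$.
Then $d(A)=0$, and the last insertion lies in $I$ by
Lemma~\ref{lem:support}(i).
The terms with $A\ne0$ vanish by \eqref{eq:closure} and the maximality
of $m(C)$. Those with $A=0$ vanish by the minimality of
$k_1+\cdots+k_r$. This contradicts \eqref{eq:absolute}.

\textit{Step 3.} We show that all $x_j$ have degree one.
Suppose that $\deg x_1\ge2$, and let $S=(x_2,\ldots,x_r)$.
By \eqref{eq:wdvv},
\[
 \sum\bigl\langle D,x_1,S_1,\{Z,Z^n,S_2\}_A\bigr\rangle_{C-A}
 =\sum\bigl\langle D,Z,S_1,\{x_1,Z^n,S_2\}_A\bigr\rangle_{C-A}.
\]
As in Step~2, every nonzero term has $d(A)=0$. It therefore has
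$c_1(A)\le0$ by Lemma~\ref{lem:classes}(iii).
By \eqref{eq:degree}, the last insertion on the right has degree at
least $n+2$, so the right-hand side is zero.

The last insertion on the left has degree at least $n+1$ and is thus a
multiple of $\pt$. The terms with $A\ne0$ vanish by the maximality of
$m(C)$. For $A=0$, only $S_2=\varnothing$ contributes.
Since $Z^{n+1}=(-1)^n\vol(\beta)\,\pt$, we obtain
\[
 \vol(\beta)\,\langle\pt,x_1,\ldots,x_r\rangle_C=0,
\]
again contradicting \eqref{eq:absolute}.

Every $x_j$ is therefore a multiple of $Z$.
The divisor equation now gives $\langle\pt\rangle_C\ne0$, which is
impossible because $c_1(C)>2$.
\end{proof}

\subsection{Composition with the reverse cobordism}

\begin{proposition}\label{prop:point}
Among the classes $C$ with $d(C)=1$, we have $\langle\pt\rangle_C=0$
whenever $m(C)\ge2$, and $\langle\pt\rangle_C\ne0$ for some $C$ with
$m(C)=1$.
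\end{proposition}

\begin{proof}
By Proposition~\ref{prop:excess} and \eqref{eq:monomial}, we can write
\[
 \Phi_C=a_C\,q^{m(C)},\qquad a_C\in\mathbb Q,
\]
with $a_C=0$ if $m(C)<0$.

Choose $\eta>0$ with $\eta\beta'<\beta$, and let
$P=X(c\beta',\eta\beta')$. This is a $\mathbb{CP}^1$-bundle over $B'$,
with top divisor $D$ and a bottom divisor $Z'$.
Cutting along the graph of $\beta$ decomposes $P$ into $X\cup_ZY'$,
where $Y'=X(\beta,\eta\beta')$.
Both pieces are the double mapping cylinder of $B\leftarrow M\to B'$.
Their union thus retracts onto $X$, and distinct classes in $X$ remain
distinct in the union.

Lemma~\ref{lem:composition} with $\mathbf t=0$ gives
\begin{equation}\label{eq:reverse}
 \sum_{\widetilde C\cdot D=1}
 \langle\pt\rangle^P_{\widetilde C}\,z^{\widetilde C}
 =\sum_{k\ge0}g_k\,\psi^k,
 \qquad
 g_k=\sum_{m(C)=k}a_Cz^C,\quad\psi=\varepsilon_{Y'}(q).
\end{equation}
Define the order of a monomial in $z$ as the intersection number of its
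exponent with $Z'$. By the analogue of \eqref{eq:area} and compactness,
each series in \eqref{eq:reverse} has finitely many terms of each order,
and these orders are bounded above. We call the largest one the order
of the series. It is additive under products, because the rational
group ring of a torsion-free abelian group is an integral domain.
Each nonzero $g_k$ has order zero.

We claim that the left-hand side of \eqref{eq:reverse} has order one.
Choose an almost complex structure for which $P\to B'$ is holomorphic.
A class with $\widetilde C\cdot D=1$ projects to a class of area
$1-\widetilde C\cdot Z'$. Hence there are no curves with
$\widetilde C\cdot Z'>1$, and those with $\widetilde C\cdot Z'=1$ are
the fibers. The fibers are regular, and one passes through each point.
This proves the claim.

It follows that $\psi$ has order $s\ge1$.
If $k$ is the largest index with $g_k\ne0$, the right-hand side of
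\eqref{eq:reverse} has order $ks$. Thus $k=1$.
Consequently, $a_C=0$ for $m(C)\ge2$, and $a_C\ne0$ for some $C$ with
$m(C)=1$.

Finally, apply \eqref{eq:composition} to $\widetilde X=X$ with
$\mathbf t=0$. Let $m(C)\ge1$. The terms with $A\ne0$ in
\eqref{eq:leading} do not contribute to the coefficient of $z^C$, since
$m(C-A)\ge2$. As $\varepsilon^0(q)|_{t=0}=1$, we obtain
$\langle\pt\rangle_C=a_C$.
\end{proof}

\section{Invariance of the systolic volume}\label{sec:invariance}

\subsection{\texorpdfstring{Proof of Theorem~\ref{thm:criterion}}{Proof of Theorem 1.2}}

\begin{lemma}\label{lem:move}
Let $d(C)=1$ and $m(C)\ge1$. Let $y_1,\ldots,y_k\in H^2(X)$, and let
$x\in I$ satisfy $\deg x\ge n+1-k$.
\begin{enumerate}
\item If $y_j\cdot C=0$ for all $j$, then
$\langle Dy_1\cdots y_k,x\rangle_C=\langle y_1\cdots y_kx\rangle_C$.
\item If $m(C)\ge2$, then $\langle Dy_1\cdots y_k,x\rangle_C=0$.
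\end{enumerate}
\end{lemma}

\begin{proof}
For each $k$, assertion (i) implies (ii).
Indeed, adding multiples of $Z$ to the $y_j$ does not change
$Dy_1\cdots y_k$, so we may assume that $y_j\cdot C=0$.
The class $y_1\cdots y_kx$ is a multiple of $\pt$, and
Proposition~\ref{prop:point} applies.

We prove (i) by induction on $k$, for all $C$ simultaneously.
For $k=0$, it is the divisor equation.
For $k\ge1$, put $w=Dy_1\cdots y_{k-1}$ and $y=y_k$.
By \eqref{eq:wdvv},
\[
 \sum_A\bigl\langle D,x,\{w,y\}_A\bigr\rangle_{C-A}
 =\sum_A\bigl\langle D,w,\{y,x\}_A\bigr\rangle_{C-A}.
\]
On the left, Lemma~\ref{lem:support}(ii) forces first $d(C-A)=1$ and
then $A=0$. This side equals $\langle wy,x\rangle_C$.

On the right, the only possible term with $d(C-A)=0$ has $A=C$.
It equals $\langle y,x,Dw\rangle_C$, which vanishes because
$y\cdot C=0$. Now suppose that $d(A)=0$ and that $A\ne0$ and $C-A$ are
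effective. Then $m(C-A)\ge2$ and $c_1(A)\le0$ by
Lemma~\ref{lem:classes}. The class $\{y,x\}_A$ lies in $I$ and has
degree at least $\deg x+1$. This term therefore vanishes by (ii) for
$k-1$. The remaining term, with $A=0$, is $\langle w,yx\rangle_C$.
By (i) for $k-1$, it equals $\langle y_1\cdots y_kx\rangle_C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Proposition~\ref{prop:point}, there is a class $C$ with
$d(C)=m(C)=1$ and $\langle\pt\rangle_C\ne0$. It has $c_1(C)=2$.
Apply Lemma~\ref{lem:move}(i) with $k=n$ and $x=Z$.
Since $\langle\pt,Z\rangle_C=\langle\pt\rangle_C$, we obtain
\begin{equation}\label{eq:products}
 \int_Dy_1\cdots y_n=\int_Zy_1\cdots y_n
 \qquad\text{whenever }y_1\cdot C=\cdots=y_n\cdot C=0.
\end{equation}
The class $D-Z$ vanishes on $C$. By \eqref{eq:normal}, it restricts to
$e'$ on $D$ and to $e$ on $Z$. Taking every $y_j$ equal to $D-Z$
proves (i).

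For (ii), note that $b_1(B)=b_1(B')=0$.
The complement of $D$ deformation retracts onto $Z$, so the Thom
isomorphism gives an exact sequence
\[
 0\longrightarrow\mathbb ZD\longrightarrow H^2(X;\mathbb Z)
 \longrightarrow H^2(Z;\mathbb Z)\longrightarrow H^1(D;\mathbb Z)=0.
\]
Let $C^\perp\subset H^2(X;\mathbb Z)$ be the kernel of evaluation on
$C$. Since $d(C)=1$, we have $H^2(X;\mathbb Z)=C^\perp\oplus\mathbb ZD$.
Restriction is thus an isomorphism $C^\perp\to H^2(Z;\mathbb Z)$.
Since $m(C)=1$, it is likewise an isomorphism
$C^\perp\to H^2(D;\mathbb Z)$.
Let $\theta$ be the second isomorphism composed with the inverse of
the first.

The map $\theta$ preserves top products by \eqref{eq:products}, and
the class $D-Z$ shows that $\theta(e)=e'$.
The class $c_1(TX)-D-Z$ also lies in $C^\perp$, and its restrictions are
$c_1(TB)$ and $c_1(TB')$. This proves (ii).
\end{proof}

\subsection{\texorpdfstring{Proof of Theorem~\ref{thm:five}}{Proof of Theorem 1.4}}

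We use Zhang's cone theorem \cite[Theorem~1.1]{Zha17}.
For a tamed almost complex structure on a closed four-manifold, the
closed cone of curves is generated by its part with $c_1\le0$ and by
the classes of certain smooth rational curves. Each of these curves is
a $(-1)$-sphere, a fiber of an $S^2$-bundle structure on the manifold,
or a line in $\mathbb{CP}^2$.

\begin{proof}[Proof of Theorem~\ref{thm:five}]
Choose compatible almost complex structures on $B$ and $B'$.
If $c_1\le\omega$ on all holomorphic spheres in one of the two bases,
then Theorem~\ref{thm:criterion} applies, after exchanging the forms if
necessary. Suppose that this holds for neither base.

The class $c_1-[\omega]$ is nonpositive on the part of the cone where
$c_1\le0$. It is also nonpositive on $(-1)$-spheres, whose areas are
positive integers. By the cone theorem, each base is therefore of one
of the following types:
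\begin{enumerate}
\item[(a)] $\mathbb{CP}^2$, with lines of area $h\in\{1,2\}$;
\item[(b)] an $S^2$-bundle over a surface of genus $g$, with symplectic
fibers of area $1$.
\end{enumerate}

In case (a), $H^2(M;\mathbb Z)=\mathbb Z/h$. The classes $e$ and $c_1$
are $h$ and $3$ times the positive generator, and $\vol(\beta)=h^2$.

In case (b), let $f$ be dual to the fiber. Then $e,f$ is a basis of
$H^2(B;\mathbb Z)$, with $e^2=\vol(\beta)$, $ef=1$, and $f^2=0$.
The identities $c_1f=2$ and $c_1^2=8-8g$ give
\[
 c_1(TB)=2e-kf,\qquad k=\vol(\beta)+2g-2.
\]
We claim that $k\ge0$. Otherwise $g=0$ and $\vol(\beta)=1$.
Then $B=\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, and its only classes
of square $-1$ are $\pm(e-f)$. They have area zero, whereas $B$ contains
a symplectic $(-1)$-sphere by \cite{McD90}. This proves the claim.

By Leray--Hirsch, multiplication by $e$ is injective on
$H^1(B;\mathbb Z)$. The Gysin sequence gives $b_1(M)=2g$ and
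$H^2(M;\mathbb Z)=\mathbb Z\,\pi^*f\cong\mathbb Z$.
Moreover, $c_1(\xi)=-k\,\pi^*f$. Thus $(M,\xi)$ determines $g$ and $k$,
and hence $\vol(\beta)$.

The group $H^2(M;\mathbb Z)$ distinguishes (a) from (b), so both bases
have the same type and the same parameters.
We conclude in all cases that $\vol(\beta)=\vol(\beta')$ and that, when
$b_1(M)=0$, there is an isometry
$H^2(B;\mathbb Z)\to H^2(B';\mathbb Z)$ preserving $e$ and $c_1$.
If $M$ is simply connected, so are the smooth manifolds $B$ and $B'$.
By Freedman's theorem \cite{Fre82}, the isometry is then induced by an
orientation-preserving homeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lerman}]
The base of $\xi_{a,b}$ has $[\omega]^2=2ab$ and
$c_1\cdot[\omega]=2(a+b)$. Both numbers are unchanged when $\omega$ is
replaced by $-\omega$. By Theorem~\ref{thm:five}, they are invariants of
the contact structure, and they determine $a$ and $b$.
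\end{proof}

\section{Regular forms with different volumes}\label{sec:examples}

\subsection{Subcritical fillings of sphere bundles}

Let $S$ be a smooth simply connected projective surface, let $n\ge4$,
and let $L_1,\ldots,L_n$ be very ample line bundles on $S$.
We identify line bundles with their first Chern classes.
Set $U=L_1^{-1}\oplus\cdots\oplus L_n^{-1}$.
Since $U^*$ is globally generated of rank greater than two, it has a
nowhere vanishing holomorphic section $s$. Let
\[
 E=\{v\in U:s(v)=0\}.
\]
Choose Hermitian metrics of positive curvature on the $L_j$.
The function $\phi(v)=|v|^2$ is then strictly plurisubharmonic on $U$
away from the zero section. Multiplying all the metrics by a function
that is $C^2$-close to $1$, we may assume that $|s|^{-2}$ is Morse.

On the unit sphere bundle $\Sigma$ of $E$, the form
$\beta=\frac1{2\pi}\operatorname{Im}\partial\phi$ is contact.
It is invariant under scalar rotation and equals $1$ on the generator
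of this action. It is therefore regular. Its base is the bundle
$\mathbb P(E)$ of lines in $E$, of complex dimension $n$, and
$e=c_1(\mathcal O(1))$.
Since $c(E)=c(U)=\prod_j(1-L_j)$, the Segre class formula gives
\begin{equation}\label{eq:segre}
 \vol(\beta)=\int_S\prod_j(1-L_j)^{-1}
 =\frac12\Bigl(\bigl(\textstyle\sum_jL_j\bigr)^2+\sum_jL_j^2\Bigr).
\end{equation}

The next lemma is a form of the known subcriticality of hyperplane
complements in scrolls; see \cite{BiC01,BiJ13}.
We include the short proof.

\begin{lemma}\label{lem:filling}
The contact manifold $(\Sigma,\ker\beta)$ bounds a subcritical Stein
domain $W$ of complex dimension $n+1$. As a smooth manifold, $W$ is a
disk bundle $p:W\to S$, and
\[
 TW\oplus\mathbb C\cong p^*(TS\oplus U)
\]
as complex vector bundles.
\end{lemma}

\begin{proof}
For $t\ge0$, the complex manifold $Y_t=\{v\in U:s(v)=t\}$ is an affine
bundle over $S$ modeled on $E$.
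Orthogonal projection identifies it smoothly with $E$, and under this
identification
\[
 \phi=t^2|s|^{-2}+|w|^2\qquad(w\in E).
\]
Fix $0<t_0<\min|s|$. For $0\le t\le t_0$, the level set
$Y_t\cap\{\phi=1\}$ avoids $\{w=0\}$. It is therefore regular and
strictly pseudoconvex. By Gray stability, all these level sets are
contactomorphic to $\Sigma$.

Set $W=Y_{t_0}\cap\{\phi\le1\}$. This disk bundle avoids the zero
section of $U$, so $\phi$ is strictly plurisubharmonic on it.
The critical points of $\phi|_W$ correspond to those of $|s|^{-2}$ and
have the same indices. These are at most $4<n+1$.
Finally, $TW\cong p^*(TS\oplus E)$ and $E\oplus\mathbb C\cong U$.
\end{proof}

We use the uniqueness theorem of Cieliebak and Eliashberg
\cite[Chapter~14]{CiE12}: on a compact manifold of dimension greater
than four, two subcritical Weinstein domain structures with homotopic
almost complex structures are Weinstein homotopic.
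By Gray stability, their boundaries are then contactomorphic.

\begin{lemma}\label{lem:same-boundary}
Let $\Sigma$ and $\Sigma'$ be constructed from $(S,L_1,\ldots,L_n)$ and
$(S',L_1',\ldots,L_n')$. Suppose that some isometry
$H^2(S';\mathbb Z)\to H^2(S;\mathbb Z)$ sends $K_{S'}+\sum_jL_j'$ to
$K_S+\sum_jL_j$, and that $\sum_j(L_j')^2=\sum_jL_j^2$.
Then $\Sigma$ and $\Sigma'$ are contactomorphic.
\end{lemma}

\begin{proof}
Let $W$ and $W'$ be the domains of Lemma~\ref{lem:filling}.
By \cite{Fre82}, the isometry is induced by an orientation-preserving
homeomorphism $S\to S'$. This gives a homotopy equivalence
$g:W\to W'$. Writing $\operatorname{sign}$ for the signature, we have
\[
 c_1(TW)=-K_S-\sum_jL_j,\qquad
 (c_1^2-2c_2)(TW)[S]=3\operatorname{sign}(S)+\sum_jL_j^2.
\]
Thus $TW$ and $g^*TW'$ have the same Chern classes. Complex vector
bundles of a given rank on a four-dimensional complex are classified
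by these classes. Hence $g$ is covered by a fiberwise complex linear
isomorphism $G:TW\to TW'$.

By the $h$-principle for immersions of manifolds with nonempty boundary
\cite{ElM02}, there is an immersion of $W$ into the interior of $W'$
whose differential is homotopic to $G$ through fiberwise isomorphisms.
Since $\dim W'\ge10>2\dim S$, a small perturbation makes it injective
on the zero section. Shrinking the fibers, we obtain an embedding
$W\to W'$ that is a homotopy equivalence.

The closure of its complement is a homology cobordism by excision and
duality. This cobordism and both of its ends are simply connected,
because the zero sections have codimension at least six.
By the $h$-cobordism theorem, it is a collar.
The embedding is therefore isotopic to a diffeomorphism $W\to W'$.
Its differential is homotopic to $G$, so it identifies the two almost
complex structures up to homotopy. The uniqueness theorem now applies.
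\end{proof}

\subsection{\texorpdfstring{Proof of Theorem~\ref{thm:examples}}{Proof of Theorem 1.1}}

We apply Lemma~\ref{lem:same-boundary} to homeomorphic surfaces with
different canonical classes. The use of such surfaces to produce
examples in higher dimensions goes back to Ruan \cite{Rua94}.

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
\textit{Step 1.} We choose the surfaces.
Start with a rational elliptic surface whose fibers are all irreducible.
For $1\le i\le N$, let $S_i$ be the Dolgachev surface obtained by
logarithmic transformations of orders $2$ and $2i+1$ along two smooth
fibers. We recall the following facts from \cite{FrM94}.
The surface $S_i$ is simply connected and projective, with $p_g=0$ and
intersection form of signature $(1,9)$. Its fiber class is
$2(2i+1)f$ for a primitive class $f$, and
\[
 K_i:=K_{S_i}=(2i-1)f.
\]
Every integral class of degree two is the Chern class of a holomorphic
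line bundle.

Choose $h\in H^2(S_i;\mathbb Z)$ with $hf=1$.
Since $f$ is characteristic, $h^2$ is odd. Adding a multiple of $f$,
we may assume that $h^2=1$. The lattice spanned by $h$ and $f$ is
unimodular. Its orthogonal complement is even, unimodular, and negative
definite of rank eight, so it is $-E_8$.
We can thus identify all the lattices $H^2(S_i;\mathbb Z)$ by
isometries that match $h$ and $f$.

\textit{Step 2.} We choose the line bundles.
Every fiber of $S_i$ has irreducible support, on which $h$ has positive
degree. Hence $h$ is relatively ample, and $h+bf$ is ample for all
large $b$. Fix an integer $b$ that works for every $i\le N$, and set
$H=a(h+bf)$. For a sufficiently large integer $a$, the classes
\[
 L_1=H-2K_i,\qquad L_2=2H+K_i,\qquad L_3=\cdots=L_n=H
\]
are very ample on $S_i$ for every $i\le N$.
Let $(\Sigma_i,\beta_i)$ be the resulting regular contact manifold.
It is an $S^{2n-3}$-bundle over $S_i$, and so is simply connected of
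dimension $2n+1$.

\textit{Step 3.} We compare the contact structures and the volumes.
Since $K_i^2=0$, we have
\[
 K_i+\sum_jL_j=(n+1)H,\qquad\sum_jL_j^2=(n+3)H^2.
\]
Neither expression depends on $i$. By Lemma~\ref{lem:same-boundary},
all the $\Sigma_i$ are contactomorphic, and the forms $\beta_i$ pull
back to regular forms supporting a single contact structure.
On the other hand, $H\cdot K_i=a(2i-1)$, so \eqref{eq:segre} gives
\[
 \vol(\beta_i)=\frac{n^2+3n+4}{2}\,H^2-(n+1)\,a\,(2i-1).
\]
These $N$ numbers are pairwise distinct.
\end{proof}

\end{document}
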